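\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Wh}{Wh}

\title[Ricci curvature, bounded geometry, and nilpotency]{Nonnegative Ricci curvature, bounded geometry,\\ and nilpotent fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

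\begin{document}

\begin{abstract}
We prove that every finitely generated virtually nilpotent group is the fundamental group of an open manifold with positive Ricci curvature and bounded geometry. Hence noncollapsing does not force the fundamental group to be virtually abelian. If the group is torsion-free nilpotent, then for any $\epsilon>0$ the injectivity radius at distance $r$ from a base point can be made at least $cr^{1-\epsilon}$. This is impossible for $\epsilon=0$ unless the group is trivial.
\end{abstract}

\maketitle

This paper concerns the fundamental groups of open (complete and noncompact) manifolds that have $\Ric\ge 0$ and do not collapse. By Milnor and Gromov, a finitely generated fundamental group of a complete manifold with $\Ric\ge0$ is virtually nilpotent \cite{Mil,Gro}. By Cheeger and Gromoll, it is virtually abelian if the manifold is closed or has $\sec\ge 0$ \cite{CG_split,CG_soul}. Nothing more holds in general: Wei realized all finitely generated torsion-free nilpotent groups on open manifolds with $\Ric>0$ \cite{Wei}, and Wilking extended this to all finitely generated virtually nilpotent groups \cite{Wil}.

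A central problem in the subject is to determine which classes of open manifolds retain the conclusion of Cheeger--Gromoll (see the introduction of \cite{NPZ_slow}). The noncollapsed manifolds are a natural candidate. Closed manifolds have positive injectivity radius, and so do open manifolds with $0\le\sec\le 1$ \cite{Sha}. In contrast, the examples of Wei and Wilking, and the later ones in \cite{BW,NPZ_12}, are built on nilmanifolds that shrink at infinity. We say that a manifold has \textit{bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded together with each of its covariant derivatives.

\begin{quest}\label{quest_main}
Let $M$ be an open manifold with $\Ric\ge 0$ and finitely generated fundamental group. If $\inf_{x}\vol B_1(x)>0$, is $\pi_1(M)$ virtually abelian? Is this true at least when $M$ has bounded geometry?
\end{quest}

We have not found this case of the problem formulated in print. Our main result shows that the answer is negative, even if the injectivity radius is required to grow almost linearly.

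\begin{thmA}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group and let $\epsilon\in(0,1)$. Then there are an open manifold $(M,p)$ with $\pi_1(M)=\Gamma$ and positive constants $c,C_0,C_1,\dots$ such that, writing $r=1+d(p,\cdot)$, we have\\
(1) $\Ric\ge c\,r^{-2}$,\\
(2) $\inj\ge c\,r^{1-\epsilon}$,\\
(3) $|\nabla^k\Rm|\le C_k\,r^{-(k+2)(1-\epsilon)}$ for all $k\ge 0$.
\end{thmA}

\begin{corB}
A finitely generated group is the fundamental group of an open manifold with $\Ric>0$ and bounded geometry if and only if it is virtually nilpotent.
\end{corB}

Two comments on Theorem A are in order. First, the exponent in (2) is optimal. If $\inj\ge cr$, then $M$ has Euclidean volume growth by Croke's inequality \cite{Cro}, so $\pi_1(M)$ is finite \cite{And,Li}. Second, the dimension $n$ of $M$ has to depend on $\epsilon$. Indeed, (2) gives $\vol B_R(p)\ge cR^{n(1-\epsilon)}$, so by Anderson's theorem \cite{And} the growth degree of $\Gamma$ is at most $n\epsilon$. The dimensions that we obtain are far larger than this bound.

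Let us place Theorem A among earlier results. Navarro, Pan, and Zhu proved virtual abelianness for manifolds with linear volume growth \cite{NPZ_lin}, and for manifolds with sublinear diameter growth that have slow relative volume growth \cite{NPZ_slow} or dimension less than $12$ \cite{NPZ_12}; the last paper lists further sufficient conditions. To our knowledge, no noncollapsed example was known whose fundamental group is finitely generated and not virtually abelian. The construction closest to ours is due to Bru\`e, Naber, and Semola \cite{BNS}. They used a Gibbons--Hawking ansatz over $S^3$, followed by a conformal change, to make finite Heisenberg groups act on closed $4$-manifolds with $\Ric>0$. We take from their work the idea of letting a commutator rotate the fibers of a circle bundle with monopole singularities. Their circles collapse, and their monopoles form an explicit symmetric configuration. Our circles expand, and our monopoles lie along submanifolds produced by obstruction theory.

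We explain the proof for the discrete Heisenberg group, whose center is generated by a commutator $\gamma=[\alpha,\beta]$. In Wei's example, $\alpha$, $\beta$, and $\gamma$ are represented by short loops near infinity. The loops in the classes $\alpha^i\beta^j$ are easy to lengthen: one adds large spheres and lets $\alpha$ and $\beta$ rotate them by Diophantine angles. This cannot work for the center, since every homomorphism to a compact Lie group kills a power of $\gamma$. We therefore look for a circle bundle that has small, but nonzero, curvature and has prescribed holonomy along the short loops in the class $\gamma$. The obstruction is a real $2$-cocycle, which matters only modulo $\Z$. Its fractional part is bounded, and it determines a map to $S^3$ with controlled derivatives. The bundle then exists away from a regular level set $\Sigma$ of this map (Proposition \ref{prop_monopole}). We close up the bundle along $\Sigma$ with the Taub--NUT metric and enlarge its fibers to $3$-spheres, so that they are able to expand. The error in the Ricci curvature is concentrated near $\Sigma$, and a superharmonic function absorbs it (Proposition \ref{prop_fill}). Each step costs only a fixed multiple of the exponent $\epsilon$, so the process can be repeated as often as needed.

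The method stops short of quadratic curvature decay, which leaves the following open.

\begin{quest}
Does Question \ref{quest_main} have a positive answer if, in addition, $|\Rm|\le Cr^{-2}$?
\end{quest}

Section \ref{sec_pre} fixes the terminology and the metric from which we start. Section \ref{sec_mono} constructs the singular circle bundles, and Section \ref{sec_fill} turns them into smooth manifolds of positive Ricci curvature. Theorem A and Corollary B are proved in Section \ref{sec_proof}. Two curvature computations are deferred to the Appendix.

\tableofcontents

\section{Preliminaries}\label{sec_pre}

\subsection{Regular triples}

The letters $c$ and $C$ denote positive constants. They may change from line to line and may depend on all data fixed so far, but never on a point or a loop. For a tensor $T$ and positive functions $\mu,\varphi$, we write
$$T=O_\mu(\varphi)\quad\text{if}\quad |\nabla^kT|\le C_k\,\varphi\,\mu^{-k}\ \text{ for all } k\ge 0,$$
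and $T=O(\varphi)$ if this holds for $k=0$. For $t$ in $\R$ or $\R/\Z$, the distance from $t$ to $\Z$ is $\|t\|$. We view $S^3$ as the group of unit quaternions and $\R^3$ as its Lie algebra.

\begin{defn}
A \textit{triple} $(E,g,r)$ is a connected open manifold $(E,g)$ with a smooth function $r:E\to[1,\infty)$ such that $c\,r\le 1+d(p,\cdot)\le Cr$ for some $p\in E$. Let $\eta\in(0,1)$, $\rho=r^{1-\eta}$, and $A\ge0$.\\
(1) The triple is \textit{$\eta$-regular} if $\Rm=O_\rho(\rho^{-2})$, $dr=O_\rho(1)$, and the universal cover $\widetilde E$ has $\inj\ge c\rho$.\\
(2) The triple is \textit{$A$-positive} if $\Ric-A\,r^{-1}\Hess r\ge c\,r^{-2}g$.\\
(3) Given a normal subgroup $\Gamma'\subseteq\pi_1(E)$, we say that \textit{$\eta$-short loops lie in $\Gamma'$} if, for some $c>0$ and all $x$, every loop at $x$ of length at most $c\rho(x)$ represents an element of $\Gamma'$.
\end{defn}

The number $A$ is a reserve of curvature that will be spent on expanding spheres.

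Regularity means that every $x\in\widetilde E$ is the center of an embedded chart of radius $c\rho(x)$ in which, after rescaling by $\rho(x)^{-1}$, the metric, its inverse, and $dr$ are bounded in every $C^k$, uniformly in $x$. All local estimates below are made in such charts. Since $r$ is Lipschitz, $\rho$ is almost constant on a ball of radius $c\rho(x)$ when $c$ is small. Properties (1) and (3) persist when $\eta$ is increased. If $E$ is $\eta$-regular and its $\eta$-short loops lie in the trivial group, then $E$ itself has $\inj\ge c\rho$.

\begin{defn}
Let $(E,g,r)$ be $\eta$-regular and let $(E',g',r')$ be $\eta'$-regular, where $\eta'\ge\eta$. Put $\rho'=(r')^{1-\eta'}$. A smooth map $\pi:E'\to E$ is \textit{tame} if it induces an isomorphism of fundamental groups, $r'=r\circ\pi$, and $d\pi=O_{\rho'}(1)$.
\end{defn}

We use a tame map to identify the two fundamental groups, and we write $r$ for $r'$. Tame maps are Lipschitz and are closed under composition. They pull back functions that are $O_\rho(1)$ to functions that are $O_{\rho'}(1)$. If the $\eta$-short loops of $E$ lie in $\Gamma'$, then so do the $\eta'$-short loops of $E'$.

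\begin{lem}\label{lem_cover}
Let $(E,g,r)$ be $\eta$-regular and let $c_0>0$ be small. There are an integer $D$ and points $x_i\in E$ such that, with $\rho_i=c_0\rho(x_i)$,\\
(1) the balls $B_{\rho_i}(x_i)$ cover $E$, and each $B_{3\rho_i}(x_i)$ meets at most $D$ other balls $B_{3\rho_j}(x_j)$;\\
(2) there are functions $\psi_i:E\to[0,1]$, equal to $1$ near $\bar B_{\rho_i}(x_i)$ and supported in $B_{2\rho_i}(x_i)$, with $\psi_i=O_\rho(1)$ uniformly in $i$.
\end{lem}

\begin{proof}
Take a maximal family of disjoint balls $B_{\rho_i/3}(x_i)$. Then (1) follows from local volume comparison. For (2), start with a $C/\rho_i$-Lipschitz cutoff function of $d(x_i,\cdot)$. Pull it back to each tangent space by the exponential map and average it against a smooth radial kernel of radius $\rho_i/10$. The curvature bounds give the estimates on all derivatives.
\end{proof}

\subsection{Ricci curvature}

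We start from a variant of Wei's metric \cite{Wei}.

\begin{prop}\label{prop_start}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group. There is $B_0=B_0(\Gamma)$ such that for all $\eta\in(0,1)$ and $A\ge0$, there is an $\eta$-regular and $A$-positive triple with fundamental group $\Gamma$, in which every loop at $x$ of length at most $r(x)$ represents a conjugate of an element of word length at most $Cr(x)^{B_0}$.
\end{prop}

Our circles are $\R/2\pi\Z$. Let $P\to(E,g)$ be a principal circle bundle with connection form $\theta$ and curvature $F=d\theta$, and let $\ell>0$ and $u$ be functions on $E$. With respect to the horizontal and vertical splitting, the metric $g+\ell^2\theta^2$ satisfies the standard formulas (see \cite[Chapter 9]{Bes})
\begin{equation}\label{eq_circle}
\begin{aligned}
\Ric&=\big(\Ric_g-\ell^{-1}\Hess_g\ell\big)\oplus\big(-\ell^{-1}\Delta_g\ell\big)+O\big(\ell|\nabla F|+|d\ell||F|+\ell^2|F|^2\big),\\
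\Hess u&=\Hess_gu\oplus\langle d\log\ell,du\rangle+O\big(\ell|F||du|\big).
\end{aligned}
\end{equation}
We write $\hol(\omega)\in\R/\Z$ for the holonomy along a loop $\omega$, normalized so that $\hol(\partial S)=\frac1{2\pi}\int_SF$.

Next, let $(W,\hat g)$ carry an isometric circle action, not necessarily free, with generator $w$. Let $h>0$ be an invariant function on $W$. The manifold $S^3\times_{S^1}W$ is the bundle over $S^2$ with fiber $W$ associated to the Hopf bundle. We give it the metric $g'$ that equals $\hat g$ on the fibers, equals $h^2g_{S^2}$ on the horizontal planes of the Hopf connection, and makes the two orthogonal. Here $g_{S^2}$ has curvature $1$.

\begin{lem}\label{lem_hopf}
With respect to the splitting into $TW$ and the horizontal plane,
\begin{align*}
\Ric_{g'}&=\Big(\Ric_{\hat g}-\frac{2\Hess h}{h}+\frac{w^\flat\otimes w^\flat}{8h^4}\Big)\oplus\Big(\frac{1-|dh|^2}{h^2}-\frac{\Delta h}{h}-\frac{|w|^2}{8h^4}\Big)g',\\
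\Hess_{g'}u&=\Hess u\oplus\langle d\log h,du\rangle\,g'
\end{align*}
for every invariant function $u$ on $W$. The operators and norms on the right are those of $\hat g$.
\end{lem}

Proposition \ref{prop_start} and Lemma \ref{lem_hopf} are proved in the Appendix.

\section{Monopoles with prescribed holonomy}\label{sec_mono}

In this section, $(E,g,r)$ is an $\eta$-regular triple. For a map $\xi$ to $\R^3-\{0\}$, we denote by $\Omega_\xi$ the pull-back of the area form of $S^2$ under $\xi/|\xi|$.

\begin{defn}\label{def_monopole}
A \textit{monopole} on $E$ consists of a properly embedded submanifold $\Sigma$ of codimension $3$, possibly empty, an orthonormal framing of its normal bundle, and a principal circle bundle $P\to E-\Sigma$ with connection $\theta$ and curvature $F$. We require the following for some $s_0>0$.\\
(1) The normal exponential map identifies $\{(z,\xi)\in\Sigma\times\R^3: |\xi|<s_0\rho(z)\}$ with a neighborhood $U$ of $\Sigma$. The second fundamental form of $\Sigma$ and the normal connection form of the framing are $O_\rho(\rho^{-1})$.\\
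(2) $F=O_\rho(\rho^{-2})$ on $E-U$. On $U$, the form $F-\frac12\Omega_\xi$ extends smoothly over $\Sigma$ and is $O_\rho(\rho^{-2})$.
\end{defn}

We are free to decrease $s_0$. The goal of this section is to prove the result below.

\begin{prop}\label{prop_monopole}
Suppose that the $\eta$-short loops of $E$ lie in a normal subgroup $\Gamma'$ of $\Gamma=\pi_1(E)$. Let $\chi:\Gamma'\to\R$ be a homomorphism that is invariant under conjugation by $\Gamma$. Then there is a map $\Phi:E\to S^3$ with the following property.

For every tame map $\pi:E'\to E$ and every $o\in S^3$, there is a monopole $(\Sigma,P,\theta)$ on $E'$ such that, at every $x\in E'$ with $|\Phi(\pi(x))-o|\ge1$,\\
(1) $d(x,\Sigma)\ge c\rho'(x)$;\\
(2) every loop $\omega$ at $x$ of length $L\le c\rho'(x)$ satisfies $\|\hol(\omega)-\chi([\omega])\|\le CL/\rho'(x)$.
\end{prop}

The map $\pi$ is included so that we can later use two values of $o$ in succession.

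A map or a form on a simplicial complex is \textit{piecewise smooth} if it is given by compatible smooth maps or forms on the closed simplices. Chains are piecewise smooth, have integer coefficients, and are subdivided when necessary. We use the simplicial de Rham theorem (see \cite[Chapters 1 and 2]{Dup}), which is also valid for $\Delta$-complexes. It says that integration from piecewise smooth forms to simplicial cochains is an isomorphism on cohomology. Moreover, integration has a right inverse $\Wh$ that commutes with $d$ and is given on each simplex by Whitney's elementary forms.

Fix a cover as in Lemma \ref{lem_cover}, with $c_0$ small. Let $K$ be the nerve of the balls $B_{3\rho_i}(x_i)$; it has dimension at most $D$. Let $\nu:E\to K$ be the map with barycentric coordinates $\psi_i/\sum_j\psi_j$. These coordinates are $O_\rho(1)$. Also, $\nu$ maps each ball $B_{c\rho(x)}(x)$ into one closed simplex, namely the one spanned by those $i$ with $x\in B_{3\rho_i}(x_i)$.

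\begin{lem}\label{lem_cocycle}
Under the assumptions of Proposition \ref{prop_monopole}, there are a real simplicial $2$-cocycle $\mathsf c$ on $K$ and a smooth $1$-form $\tau$ on $E$ with $d\tau=\nu^*\Wh(\mathsf c)$, such that the following holds. If $\omega$ is a loop in $E$ and $\nu\circ\omega$ bounds a disc $S$ in $K$, then $[\omega]\in\Gamma'$ and
$$\int_\omega\tau-\int_S\Wh(\mathsf c)=\chi([\omega]).$$
\end{lem}

\begin{proof}
Let $\Lambda=\Gamma/\Gamma'$. Because short loops lie in $\Gamma'$, the $\Lambda$-cover of $E$ is trivial over each $B_{10\rho_i}(x_i)$. Choose a section over each of these balls. If $B_{3\rho_j}(x_j)$ meets $B_{3\rho_i}(x_i)$, then it is a connected subset of $B_{10\rho_i}(x_i)$, so the two sections differ on it by a single element of $\Lambda$. These elements define a $\Lambda$-cover of $K$ whose pull-back under $\nu$ is the given cover of $E$.

Let $Z$ be the mapping cylinder of $\nu$, and regard $B\Gamma\to B\Lambda$ as an inclusion. By the previous paragraph, the classifying map $E\to B\Gamma$ extends to a map of pairs $(Z,E)\to(B\Lambda,B\Gamma)$. The boundary map identifies $\pi_2(B\Lambda,B\Gamma)$ with $\Gamma'$, so the relative Hurewicz theorem gives
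$$H_2(B\Lambda,B\Gamma;\Z)=\Gamma'/[\Gamma,\Gamma'].$$
Thus $-\chi$ pulls back to a class in $H^2(Z,E;\R)$ whose value on the relative cycle given by $(S,\omega)$ is $-\chi([\omega])$.

Let $\mathsf c$ represent the image of this class in $H^2(K;\R)$. Then $\nu^*\Wh(\mathsf c)=d\tau$ for some $\tau$. The pair $(\Wh(\mathsf c),\tau)$ defines a relative class, with value $\int_S\Wh(\mathsf c)-\int_\omega\tau$ on $(S,\omega)$. The two relative classes have the same image in $H^2(K;\R)$, so their difference comes from $H^1(E;\R)$. We remove it by adding a closed form to $\tau$.
\end{proof}

We have no useful bound on $\mathsf c$. The next lemma replaces it, modulo $\Z$, by bounded data. Rounding cochains in order to build maps with controlled derivatives is a familiar device in quantitative topology; see, for example, \cite{CDMW}. Below, $\vol$ is the invariant $3$-form on $S^3$ with total integral $1$.

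\begin{lem}\label{lem_sphere}
Let $\mathsf c$ be a real $2$-cocycle on a simplicial complex $K$ of dimension at most $D$. Then there are a piecewise smooth map $\Psi:K\to S^3$ and a piecewise smooth $2$-form $b$ on $K$ such that\\
(1) on each simplex, the $C^k$-norms of $\Psi$ and $b$ are bounded in terms of $D$ and $k$ alone;\\
(2) $db=\Psi^*\vol$;\\
(3) if $S$ is a $2$-cycle in $K$ and $Q$ is a $3$-chain in $S^3$ with $\partial Q=\Psi_*S$, then
$$\int_S\big(b-\Wh(\mathsf c)\big)\equiv\int_Q\vol\pmod\Z.$$
\end{lem}

\begin{proof}
Let $\mathcal K$ be the finite $\Delta$-complex whose $m$-simplices, $m\le D$, are the $3$-cocycles on the standard $m$-simplex with values in $\{-1,0,1\}$. Its face maps are given by restriction. It carries a tautological integral $3$-cocycle $\mathsf k$.

\textbf{Claim:} There are an integer $N\ge1$ and a piecewise smooth map $\Psi_0:\mathcal K\to S^3$ that sends the $2$-skeleton to $1$ and has degree $N\mathsf k(\sigma)$ on each $3$-simplex $\sigma$.

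On the $3$-skeleton such a map exists with $N=1$. It extends over the $4$-skeleton since $\mathsf k$ is a cocycle. For $m\ge5$, the group $\pi_{m-1}(S^3)$ is finite \cite{Ser}, say of order $t$. The $t$-th power map of the group $S^3$ induces multiplication by $t$ on all homotopy groups. Composing with it therefore kills the obstructions to extending over the $m$-skeleton, and it multiplies $N$ by $t$. After finitely many steps we have a continuous map, which we smooth simplex by simplex, relative to the $2$-skeleton. This proves the claim.

The closed form $\Psi_0^*\vol-N\Wh(\mathsf k)$ integrates to zero over every $3$-simplex, so it equals $db_0$ for a piecewise smooth $2$-form $b_0$. The integrals of $b_0$ over the $2$-simplices form a cocycle. After subtracting the Whitney form of this cocycle, we may assume that they all vanish. Note that $N$, $\Psi_0$, and $b_0$ depend only on $D$.

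Order the vertices of $K$ and write $\mathsf c/N=\mathsf n+\mathsf f$, where $\mathsf n$ is an integral cochain and $\mathsf f$ has values in $[0,1)$ on the ordered $2$-simplices. The coboundary $d\mathsf f=-d\mathsf n$ has values in $\{-1,0,1\}$. Restricting it to the simplices of $K$ defines a map of $\Delta$-complexes $\iota:K\to\mathcal K$ with $\iota^*\mathsf k=d\mathsf f$. We put
$$\Psi=\Psi_0\circ\iota,\qquad b=N\Wh(\mathsf f)+\iota^*b_0.$$
Then (1) and (2) hold.

For (3), write $S=S_0+\partial S_1$, where $S_0$ is a simplicial cycle. We have
$$\int_{S_0}\big(b-\Wh(\mathsf c)\big)=-N\mathsf n(S_0)\in\Z,\qquad \int_{\partial S_1}\big(b-\Wh(\mathsf c)\big)=\int_{\Psi_*S_1}\vol.$$
Since $\Psi_*S_0$ is supported at one point, $Q-\Psi_*S_1$ is a cycle up to a chain supported at that point. Hence its volume is an integer, and (3) follows.
\end{proof}

We also need a uniform version of Sard's theorem. The argument by colors is a simple case of the one in \cite{Don}.

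\begin{lem}\label{lem_trans}
Let $\Phi:E\to S^3\subset\R^4$ satisfy $\Phi=O_\rho(1)$ and let $o\in S^3$. Then there is a map $v:E\to\R^3$ with $|v|\le1/10$ and $v=O_\rho(1)$ such that $\Phi'=\exp(v)\Phi$ satisfies
\begin{equation}\label{eq_trans}
|\Phi'-o|+\rho\,\mathfrak s(d\Phi')\ge c.
\end{equation}
Here $\mathfrak s$ denotes the third singular value, which is positive exactly for surjective differentials.
\end{lem}

\begin{proof}
Color the indices in Lemma \ref{lem_cover} by $1,\dots,D+1$ so that the balls $B_{3\rho_i}(x_i)$ of each color are disjoint. Put $\Phi_0=\Phi$ and
$$\Phi_l=\exp\Big(\sum_{i\text{ of color }l}\psi_iv_i\Big)\Phi_{l-1},$$
where the $v_i\in\R^3$ are constants with $|v_i|\le\epsilon_l$. We show by induction that $\Phi_l$ can be made to satisfy \eqref{eq_trans} on all balls $\bar B_{\rho_i}(x_i)$ of color at most $l$. Passing from $\Phi_{l-1}$ to $\Phi_l$ changes the left side of \eqref{eq_trans} by at most $C\epsilon_l$. So a small $\epsilon_l$ preserves the inequality, with half the constant, on the balls of the earlier colors.

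Let $i$ have color $l$. In rescaled exponential coordinates at $x_i$, the map $\Phi_{l-1}$ belongs to a fixed $C^\infty$-compact family of maps from the closed unit ball to $S^3$. For each member $\phi$ of this family, Sard's theorem gives $v_\phi$ with $|v_\phi|\le\epsilon_l$ such that $o$ is a regular value of $\exp(v_\phi)\phi$. The resulting positive lower bound in \eqref{eq_trans} persists, with the same $v_\phi$, on a $C^1$-neighborhood of $\phi$. Finitely many of these neighborhoods cover the family. Thus we can choose the $v_i$ so that the lower bound is independent of $i$.

Finally, if all $\epsilon_l$ are small, then the product of the $D+1$ exponentials is $\exp(v)$ with $|v|\le 1/10$ and $v=O_\rho(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_monopole}]
Let $\mathsf c,\tau,\Psi,b$ be given by Lemmas \ref{lem_cocycle} and \ref{lem_sphere}, and put $\Phi=\Psi\circ\nu$. We will use only three facts about $\nu$ and $\tau$: the coordinates of $\nu$ are $O_\rho(1)$, the map $\nu$ sends balls of radius $c\rho$ into single simplices, and the conclusion of Lemma \ref{lem_cocycle} holds. All three pass to $\nu\circ\pi$ and $\pi^*\tau$, with $\rho'$ in place of $\rho$. So we may assume that $\pi$ is the identity.

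Let $v$ and $\Phi'$ be given by Lemma \ref{lem_trans}, and put $\Sigma=(\Phi')^{-1}(o)$. Near $\Sigma$, write $\Phi'=o\exp(y)$ with $y\in\R^3$. We frame the normal bundle of $\Sigma$ by the unique orthonormal frame in which $dy$ is a positive definite symmetric matrix. By \eqref{eq_trans} and the implicit function theorem, applied in the charts of $\widetilde E$, Definition \ref{def_monopole}(1) holds for small $s_0$. For the same reason, $|\Phi'-o|\ge c$ outside $U$. We may also assume that on $U$
\begin{equation}\label{eq_y}
|\Phi'-o|<\tfrac14,\qquad \rho|y|\le C|\xi|,\qquad \rho\langle y,\xi\rangle\ge c|\xi|^2.
\end{equation}
Conclusion (1) is clear, because $|\Phi(x)-o|\ge1$ implies $|\Phi'(x)-o|\ge9/10$.

Next we construct the bundle. Let $K^+=K\times\bar B_1(0)\subset K\times\R^3$, and define
$$\nu^+=(\nu,v):E\to K^+,\qquad \Psi^+:K^+\to S^3,\quad \Psi^+(k,v)=\exp(v)\Psi(k).$$
Thus $\Phi'=\Psi^+\circ\nu^+$. The homotopy formula for $(t,k,v)\mapsto\exp(tv)\Psi(k)$ extends $b$ from $K\times\{0\}$ to a form $b^+$ on $K^+$ with $db^+=(\Psi^+)^*\vol$ and with uniform $C^k$-bounds. Every cycle in $K^+$ is homologous to one in $K\times\{0\}$, so Lemma \ref{lem_sphere}(3) also holds for $\Psi^+$ and $b^+$.

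Let $\varpi$ be the primitive of $\vol$ on $S^3-\{o\}$ that is invariant under rotations about $o$. Near $o$, it is the sum of $-\frac1{4\pi}\Omega_y$ and a smooth form. On the open set $K^\circ=K^+-(\Psi^+)^{-1}(o)$, consider the closed form
$$\beta=b^+-(\Psi^+)^*\varpi.$$
For a $2$-cycle in $K^\circ$ we can take $Q$ inside $S^3-\{o\}$. Then Lemma \ref{lem_sphere}(3) says that $\beta-\Wh(\mathsf c)$ has integral periods on $K^\circ$. Hence
$$\mathfrak h_0(\partial S)=\int_S\big(\beta-\Wh(\mathsf c)\big)$$
is a well-defined homomorphism from the $1$-boundaries of $K^\circ$ to $\R/\Z$. Since $\R/\Z$ is divisible, $\mathfrak h_0$ extends to all $1$-cycles. For a $1$-cycle $\omega$ in $E-\Sigma$, put
$$\mathfrak h(\omega)=\mathfrak h_0(\nu^+_*\omega)+\int_\omega\tau\in\R/\Z.$$
On boundaries, the terms involving $\mathsf c$ cancel, and we obtain
$$\mathfrak h(\partial S)=\frac1{2\pi}\int_SF,\qquad F:=2\pi(\nu^+)^*\beta.$$
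A homomorphism on $1$-cycles with this property is the holonomy of a circle bundle with a connection of curvature $F$ \cite{CS}. This gives $(P,\theta)$ over $E-\Sigma$.

Let $\omega$ be a loop as in (2). The loop $\nu^+\circ\omega$ has length at most $CL/\rho$, and it lies in the product of one simplex with $\bar B_1(0)$. Let $S$ be the linear cone over it with vertex $\nu^+(x)$. If $L/\rho$ is small, then $|\Psi^+-o|\ge1/2$ on $S$, so $\beta$ is bounded on $S$. By Lemma \ref{lem_cocycle},
$$\mathfrak h(\omega)=\int_S\beta+\chi([\omega])=\chi([\omega])+O(L^2/\rho^2).$$
This proves (2). Note that $\omega$ does not meet $U$.

It remains to arrange Definition \ref{def_monopole}(2). By construction it holds with $\Omega_y$ in place of $\Omega_\xi$. By \eqref{eq_y}, the straight-line homotopy from $y$ to $\xi/\rho(z)$ has norm comparable to $|\xi|/\rho$. The homotopy formula therefore gives $\Omega_y-\Omega_\xi=d\alpha$ on $U-\Sigma$, where $\alpha=O_{|\xi|}(|\xi|^{-1})$. We multiply $\alpha/2$ by a cutoff function of $|\xi|/\rho(z)$ that equals $1$ near $0$ and is supported in $[0,s_0)$, and we subtract the result from $\theta$. The new connection satisfies Definition \ref{def_monopole}(2) and agrees with the old one outside $U$.
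\end{proof}

\section{Positive Ricci curvature over a monopole}\label{sec_fill}

This section is devoted to the following result.

\begin{prop}\label{prop_fill}
Let $0<\eta<1/10$, $a=1-10\eta$, $A\ge0$, and $c_1>0$. Let $(E,g,r)$ be an $\eta$-regular and $(A+3a)$-positive triple with a monopole $(\Sigma,P,\theta)$. Then there are a $10\eta$-regular and $A$-positive triple $(E',g',r)$ and a tame map $\pi:E'\to E$ with the following property. If $x\in E'$ and $d(\pi(x),\Sigma)\ge c_1\rho(\pi(x))$, then every loop $\omega$ at $x$ of length $L\le c\,r(x)^a$ satisfies
$$\|\hol(\pi\circ\omega)\|\le CL/r(x)^a.$$
\end{prop}

The construction has three parameters: a small $s_1$, a large $H$, and a small $\delta$, chosen in this order. Until all three are fixed, constants do not depend on them unless we say so. We use the scales
$$\lambda=\delta r^{-\eta},\qquad \sigma=\lambda^2\rho,\qquad \ell=\lambda^9\rho=\delta^9r^a.$$
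The exponents are chosen so that
\begin{equation}\label{eq_scales}
\ell\sigma^{-3}=\lambda^3\rho^{-2}\le\delta^3r^{-2},\qquad \ell\rho\le\sigma^2.
\end{equation}
On $U$, let $s=|\xi|$, and let $\bar\rho,\bar\lambda,\bar\sigma,\bar\ell$ be the values of $\rho,\lambda,\sigma,\ell$ at the foot point $z$. We take $s_0$ so small that each is within a factor $2$ of the original function. We put
$$\mu=s+\bar\ell.$$
Fix a smooth function $\kappa:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

We first close up $P$ along $\Sigma$ by the Gibbons--Hawking ansatz \cite{GH}. Let $V=1+\kappa(s/\bar\sigma)\,\ell/(2s)$ on $U-\Sigma$ and $V=1$ elsewhere. Define a metric on $P$ by
\begin{equation}\label{eq_gW}
g_W=g+(V-1)|d\xi|^2+\ell^2V^{-1}\theta^2.
\end{equation}
Let $\mathbb C^2\to\R^3$, $\zeta\mapsto\xi$, be the quadratic Hopf map, so that $s=|\zeta|^2$. Its standard connection is $\theta_0=\vartheta/s$, where $\vartheta=\mathrm{Im}(\bar\zeta\cdot d\zeta)$. We orient the map so that $d\theta_0=\frac12\Omega_\xi$. For a constant $\ell_0>0$, the Taub--NUT metric
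$$g_{TN}=V_0|d\xi|^2+\ell_0^2V_0^{-1}\theta_0^2,\qquad V_0=1+\frac{\ell_0}{2s},$$
is a complete Ricci-flat metric on $\mathbb C^2$. On functions of $\xi$, its Laplacian is $V_0^{-1}\Delta_{\R^3}$.

\begin{lem}\label{lem_model}
The space $W=P\cup\Sigma$ is a smooth manifold with a smooth proper projection to $E$, and $g_W$ extends to a smooth invariant metric on it. Near the part of $W$ over the normal disc $\{z=z_0,\ s\le s_0\bar\rho/2\}$, we can locally identify $W$ with an open subset of $\R^{\dim\Sigma}\times\mathbb C^2$ so that, along this part,
$$g_W-G=O_\mu(\mu/\rho),\qquad dr=O_\mu(1).$$
Here $G=|dz|^2+g_{TN}$ with $\ell_0=\ell(z_0)$, and the norms and derivatives are those of $G$.
\end{lem}

\begin{proof}
We work over the universal cover, and we use normal coordinates $z$ on $\Sigma$, centered at $z_0$ and of radius $c\rho$. By the Poincar\'e lemma, $F-\frac12\Omega_\xi=d\alpha$ on the corresponding piece of $U$, where $\alpha=O_\rho(\rho^{-1})$ is smooth across $\Sigma$. The complement of $\Sigma$ in this piece is simply connected, so a bundle with connection over it is determined by its curvature. Hence $P$ is identified there with an open subset of $\R^{\dim\Sigma}\times(\mathbb C^2-\{0\})$, with $\theta=\theta_0+\alpha$.

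Two such identifications differ by a circle-valued function whose differential is the difference of the two forms $\alpha$. This function extends smoothly over $\Sigma$. So adding $\{\zeta=0\}$ defines a smooth manifold $W$ with a circle action. Using $|d\xi|^2=4s|d\zeta|^2-4\vartheta^2$, we find that for $s\le\bar\sigma$
\begin{equation}\label{eq_core}
g_W=g+2\ell|d\zeta|^2+\frac{-4\ell\,\vartheta^2+4\ell^2\,\vartheta\alpha+2\ell^2s\,\alpha^2}{2s+\ell}.
\end{equation}
This is smooth and positive definite at $\zeta=0$.

For the estimates, note that the model $G$ has $\Rm=O_\mu(\mu^{-2})$, and that the forms $dz_i$, $d\xi_i$, $ds$ are $O_\mu(1)$. The same is true of $\ell_0\theta_0$ where $s\ge\ell_0$, and of $\ell_0^{1/2}d\zeta$ and $\vartheta$ where $s\le \ell_0$. These facts follow from the formula for $g_{TN}$ after scaling to $\ell_0=1$. Consequently, a function $u$ on $U$ with $du=O_\rho(\rho^{-1})$ satisfies $u-u(z_0,0)=O_\mu(\mu/\rho)$ along $\{z=z_0\}$. This applies to the coefficients of $g$, which are Euclidean at $(z_0,0)$, and to $\ell/\ell_0$ and $r/\rho(z_0)$. Also, $\ell\alpha=O_\mu(\ell/\rho)$.

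Now $G$ is obtained from $g_W$ by replacing $g$, $\ell$, $\alpha$, and $\kappa$ with the Euclidean metric, $\ell_0$, $0$, and $1$. The first three replacements change the metric by $O_\mu(\mu/\rho)$; use \eqref{eq_core} for $s\le\ell_0$ and \eqref{eq_gW} for $s\ge\ell_0$. The last one matters only for $s\ge\bar\sigma$. There it changes the metric by $O_\mu(\ell/s)$, and $\ell/s\le Cs/\rho$ by \eqref{eq_scales}.
\end{proof}

Near $\Sigma$, the Ricci curvature of $g_W$ may be as negative as $-C/(\mu\rho)$. We compensate by a conformal change, and we cancel the Hessian term that this produces by changing the radius of a small sphere. Related uses of a conformal factor together with a weight, and of a small warped $2$-sphere, appear in \cite{CMT} and \cite{HNW}. Let $s_1\le s_0/4$, and define
$$f=H\bar\lambda^2\Big(1+\frac{s}{\bar\sigma}\Big)^{-1/2}\kappa\Big(\frac{s}{s_1\bar\rho}\Big)$$
over $U$, and $f=0$ elsewhere. This is a smooth invariant function on $W$, because $s=|\zeta|^2$ is smooth on $W$. It satisfies $0\le f\le H\delta^2$.

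\begin{lem}\label{lem_f}
Let $\varphi=H\bar\rho^{-1}(1+s/\bar\sigma)^{-3/2}$. If $s_1$ and then $\delta$ are small enough, the following hold with respect to $g_W$.\\
(1) On $\{s\le s_1\bar\rho\}$, we have $df=O_\mu(\varphi)$ and $-\Delta f\ge\varphi/(4\mu)-C\varphi/\rho$.\\
(2) Elsewhere, $\rho|df|+\rho^2|\Delta f|\le C(s_1)H\lambda^3$.
\end{lem}

\begin{proof}
On $\{s\le s_1\bar\rho\}$, the derivative of $f$ in $s$ is $-\varphi/2$. Each further derivative in $s$ costs a factor $C/(s+\bar\sigma)\le C/\mu$. Each derivative in $z$ costs a factor $C/\rho$, and $f=(s+\bar\sigma)\varphi\le C\rho\varphi$. Hence $df=O_\mu(\varphi)$, and the $z$-derivatives contribute $O(\varphi/\rho)$ to $\Delta_Gf$. If $t$ is the radial coordinate on $\R^3$, then
$$-\Delta_{\R^3}(1+t)^{-1/2}=\frac1t(1+t)^{-3/2}-\frac34(1+t)^{-5/2}\ge\frac1{4t}(1+t)^{-3/2}.$$
So the Taub--NUT factor contributes at least $\varphi/(4sV_0)\ge\varphi/(4\mu)$ to $-\Delta_Gf$. By Lemma \ref{lem_model}, replacing $G$ with $g_W$ changes the Laplacian of $f$ by $O(\varphi/\rho)$. This proves (1).

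On $\{s\ge s_1\bar\rho\}$ we have $V=1$ and $f=O_\rho(H\lambda^3)$ as a function on $E$, with constants depending on $s_1$. This gives (2).
\end{proof}

Let $m=\dim W$. We put
$$E'=S^3\times_{S^1}W,\qquad \hat g=e^{2f}g_W,\qquad h=\ell\,e^{-(m-2)f/2},$$
and we give $E'$ the metric $g'$ of Lemma \ref{lem_hopf}. Let $\pi:E'\to E$ be the natural projection.

\begin{lem}\label{lem_positive}
The parameters can be chosen so that $\mathcal R:=\Ric_{g'}-A\,r^{-1}\Hess_{g'}r\ge c\,r^{-2}g'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem_hopf}, $\mathcal R$ has no mixed terms between $TW$ and the $S^2$-directions. For fixed $H$, the function $f$ tends to $0$ uniformly as $\delta\to0$. Hence $h/\ell\to1$, and $|w|_{\hat g}\le e^f\ell$. In the $S^2$-directions, Lemmas \ref{lem_hopf}, \ref{lem_model}, and \ref{lem_f} then give
$$\mathcal R\ge\frac{1}{2\ell^2}-\frac{C(s_1,H)}{\ell\rho}.$$
This is at least $r^{-2}$ when $\delta$ is small.

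We turn to $TW$. From now on, Hessians and norms are those of $g_W$. Recall that
$$\Ric_{\hat g}=\Ric_{g_W}-(m-2)\Hess f-(\Delta f)g_W+O(|df|^2),$$
and that $\Hess_{\hat g}u=\Hess u+O(|df||du|)$ for any function $u$. By the choice of $h$,
$$-2h^{-1}\Hess_{\hat g}h=-2\ell^{-1}\Hess\ell+(m-2)\Hess f+O(|df|^2+|df|/\rho).$$
The two Hessians of $f$ cancel, and we obtain $\mathcal R|_{TW}=\mathcal T+\mathcal E$, where
\begin{align*}
\mathcal T&=\Ric_{g_W}-2\ell^{-1}\Hess\ell-A\,r^{-1}\Hess r+\frac{\hat g(w,\cdot)^2}{8h^4},\\
\mathcal E&=-(\Delta f)g_W+O(|df|^2+|df|/\rho).
\end{align*}

\textbf{Claim 1:} We can fix $s_1$ so that, for any $H$ and all small $\delta$, we have $\mathcal E\ge\varphi/(8\mu)$ on $\{s\le s_1\bar\rho\}$, and $\mathcal E\ge-C(s_1,H)\delta^3r^{-2}$ elsewhere.

On the first set, Lemma \ref{lem_f}(1) gives
$$\mathcal E\ge\frac{\varphi}{\mu}\Big(\frac14-C\frac\mu\rho-C\mu\varphi\Big).$$
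Here $\mu/\rho\le C(s_1+\delta^9)$ and $\mu\varphi\le(s+\bar\sigma)\varphi=f\le H\delta^2$. This proves the first inequality. The second follows from Lemma \ref{lem_f}(2) and \eqref{eq_scales}.

\textbf{Claim 2:} For small $\delta$, we have $\mathcal T\ge c\,r^{-2}$ outside $\{s<2\bar\sigma\}$.

In this region $g_W=g+\ell^2\theta^2$, $|F|\le C\sigma^{-2}$, and $|\nabla F|\le C\sigma^{-3}$. So the error terms in \eqref{eq_circle} contribute $O(\ell\sigma^{-3})=O(\delta^3r^{-2})$ to $\mathcal T$. Up to these errors, $\mathcal T$ has no mixed terms, and its horizontal part is
$$\Ric_g-3\ell^{-1}\Hess_g\ell-A\,r^{-1}\Hess_gr=\Ric_g-(A+3a)\,r^{-1}\Hess_gr+3a(1-a)\,r^{-2}dr^2.$$
This is at least $c\,r^{-2}$, since $E$ is $(A+3a)$-positive. The vertical part is at least $\frac1{10}\ell^{-2}-C\rho^{-2}$, because of the last term of $\mathcal T$. This proves Claim 2.

For small $\delta$, the two claims prove the lemma outside $\{s<2\bar\sigma\}$. On $\{s\le2\bar\sigma\}$, Lemma \ref{lem_model} and the Ricci-flatness of $G$ give $\mathcal T\ge-C/(\mu\bar\rho)$, while $\varphi\ge H/(6\bar\rho)$. By Claim 1,
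$$\mathcal R|_{TW}\ge\Big(\frac H{48}-C\Big)\frac1{\mu\bar\rho}.$$
We fix $H$ so that the bracket is at least $1$, and then we fix $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_fill}]
We fix the parameters as in Lemma \ref{lem_positive}, with $\delta$ also small in terms of $c_1$. Constants may now depend on them, so $\ell$ is comparable to $r^a$.

The map $\pi$ is proper and surjective, and $g'\ge\pi^*g$. Hence $E'$ is complete and noncompact. Over $E-\Sigma$, the map $\pi$ is the sphere bundle $P\times_{S^1}S^3$. The submanifolds $\Sigma\subset E$ and $\pi^{-1}(\Sigma)=S^2\times\Sigma\subset E'$ have codimensions $3$ and $4$. Thus $E'$ is connected and $\pi$ induces an isomorphism of fundamental groups. In particular, the universal cover of $E'$ is the pull-back of $\widetilde E$.

We check regularity over a point of $\widetilde E$, after rescaling by $\ell^{-1}$. By Lemma \ref{lem_f}, $f=O_\ell(1)$. If the point has $s\le10\bar\ell$, we use Lemma \ref{lem_model}. It shows that over a neighborhood of radius comparable to $\ell$, the metric $g'$, its inverse, and $\pi$ are uniformly bounded in every $C^k$ on a fixed domain in $S^3\times_{S^1}(\R^{\dim\Sigma}\times\mathbb C^2)$. At any other point, $P$ has a trivialization over the ball of radius $c\ell$ whose connection form is $O_\ell(\ell^{-1})$. The same bounds then hold on the product of this ball with $S^3$. These domains are embedded in the universal cover of $E'$. It follows that $\Rm_{g'}=O_\ell(\ell^{-2})$, that the universal cover has $\inj\ge c\ell$, and that $d\pi$ and $dr$ are $O_\ell(1)$.

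The same local description shows that the preimage of any ball $B_{\ell(x)}(x)$ has diameter at most $C\ell(x)$. Covering a minimal geodesic from $p$ by a chain of such balls, we see that the distance to a base point of $E'$ is at most $Cr$. The opposite inequality holds because $\pi$ is Lipschitz. So $(E',g',r)$ is a $10\eta$-regular triple and $\pi$ is tame. The triple is $A$-positive by Lemma \ref{lem_positive}.

Finally, let $\omega$ be a loop as in the statement. Then $\pi\circ\omega$ avoids $\{s\le2\bar\sigma\}$. Over the complement of this set, $g'$ is uniformly equivalent to the connection metric on $P\times_{S^1}S^3$ with round fibers of radius $\ell$. Trivialize this bundle along $\pi\circ\omega$ by parallel transport. Then $\omega$ becomes a path in the unit sphere $S^3$ of length at most $CL/\ell$, and its endpoints differ by the Hopf rotation through the angle $\pm2\pi\hol(\pi\circ\omega)$. This gives the required estimate.
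\end{proof}

\section{Almost linear growth of the injectivity radius}\label{sec_proof}

We now combine Propositions \ref{prop_monopole} and \ref{prop_fill} to prove Theorem A and Corollary B. A single monopole gives no information near its singular set, so we use two at a time.

\begin{lem}\label{lem_character}
Let $0<\eta<1/100$ and $A\ge0$. Let $(E,g,r)$ be an $\eta$-regular and $(A+6-330\eta)$-positive triple whose $\eta$-short loops lie in a normal subgroup $\Gamma'$. Let $\chi:\Gamma'\to\R$ be a homomorphism that is invariant under conjugation by $\pi_1(E)$. Then there is a $100\eta$-regular and $A$-positive triple $E''$, with a tame map to $E$, in which every loop $\omega$ at $x$ of length $L\le c\,r(x)^{1-100\eta}$ satisfies
$$\|\chi([\omega])\|\le CL/r(x)^{1-100\eta}.$$
\end{lem}

\begin{proof}
Let $\Phi:E\to S^3$ be given by Proposition \ref{prop_monopole}. We take the monopole on $E$ corresponding to $o=1$ and apply Proposition \ref{prop_fill}, with $c_1$ as in Proposition \ref{prop_monopole}(1). This gives a $10\eta$-regular triple $E'$ with a tame map to $E$. It is $(A+3-300\eta)$-positive. We then take the monopole on $E'$ corresponding to the same $\Phi$ and to $o=-1$, and we apply Proposition \ref{prop_fill} again to obtain $E''$.

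Every point of $S^3$ has distance at least $1$ from $1$ or from $-1$. So at each $x\in E''$, the holonomy estimates of both propositions apply to one of the two monopoles. Together they give the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem A]
By refining the upper central series, we choose a central series
$$\Gamma=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_k=\{1\}$$
with infinite cyclic quotients. Let $\chi_j:\Gamma_{j-1}\to\Z$ be a surjection with kernel $\Gamma_j$. It is invariant under conjugation by $\Gamma$. Subgroups of a finitely generated nilpotent group are at most polynomially distorted \cite{Osi}. Hence there is $B=B(\Gamma)\ge 1$ such that, in any triple given by Proposition \ref{prop_start}, a loop $\omega$ at $x$ of length at most $r(x)$ with $[\omega]\in\Gamma_{j-1}$ satisfies
\begin{equation}\label{eq_poly}
|\chi_j([\omega])|\le Cr(x)^B.
\end{equation}

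We choose the exponents backwards. Put $\eta_k=\epsilon$. Given $\eta_j$, choose an integer $d_j\ge4B/\eta_j$ and put $\eta_{j-1}=100^{-d_j}\eta_j/2$. Let
$$A_j=\sum_{l=j+1}^k\ \sum_{i=0}^{d_l-1}\big(6-330\cdot100^i\eta_{l-1}\big),\qquad j=0,\dots,k.$$
All summands are positive, and $A_k=0$. Let $E_0$ be the $\eta_0$-regular and $A_0$-positive triple from Proposition \ref{prop_start}.

\textbf{Claim:} For each $j$, there is an $\eta_j$-regular and $A_j$-positive triple $E_j$, with a tame map to $E_0$, whose $\eta_j$-short loops lie in $\Gamma_j$.

This is trivial for $j=0$. Suppose that $E_{j-1}$ has been constructed, and write $d=d_j$. For a nonzero integer $m$, the set of $t\in[0,1]^d$ with $\max_i\|mt_i\|<|m|^{-2/d}$ has measure at most $2^dm^{-2}$. By the Borel--Cantelli lemma, we can choose $t$ such that
\begin{equation}\label{eq_dioph}
\max_{1\le i\le d}\|mt_i\|\ge c\,|m|^{-2/d}\quad\text{for all } m\in\Z-\{0\}.
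\end{equation}
We apply Lemma \ref{lem_character} $d$ times in succession, with $\Gamma'=\Gamma_{j-1}$ and $\chi=t_1\chi_j,\dots,t_d\chi_j$. The assumption on short loops is inherited at each step. The result is a triple $E_j$ that is $(\eta_j/2)$-regular and $A_j$-positive, with a tame map to $E_0$.

Let $\omega$ be a loop at $x\in E_j$ of length $L\le c\,r(x)^{1-\eta_j/2}$. Then $[\omega]\in\Gamma_{j-1}$. Put $m=\chi_j([\omega])$. Since tame maps are Lipschitz and preserve $r$, the estimates from all $d$ steps apply to the projections of $\omega$, and so does \eqref{eq_poly}. Thus
$$\max_i\|mt_i\|\le CL/r(x)^{1-\eta_j/2},\qquad |m|\le Cr(x)^B.$$
If $m\ne0$, then \eqref{eq_dioph} yields
$$L\ge c\,r(x)^{1-\eta_j/2-2B/d}\ge c\,r(x)^{1-\eta_j}.$$
Therefore the $\eta_j$-short loops of $E_j$ lie in $\ker\chi_j=\Gamma_j$. This proves the claim.

Let $M=E_k$. It has fundamental group $\Gamma$, and $r$ is comparable to $1+d(p,\cdot)$. Since $M$ is $0$-positive, (1) holds. Since $M$ is $\epsilon$-regular and its $\epsilon$-short loops are null-homotopic, (2) and (3) hold.
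\end{proof}

\begin{proof}[Proof of Corollary B]
The necessity is the theorem of Milnor and Gromov \cite{Mil,Gro}. For the converse we pass to a finite extension in the manner of Wilking \cite{Wil}.

Let $\Gamma$ be finitely generated and virtually nilpotent. Choose a torsion-free nilpotent normal subgroup $\Gamma'$ of finite index $m$, and let $M$ be given by Theorem A for $\Gamma'$. The set
$$X=\{\phi:\Gamma\to\widetilde M\mid\phi(\gamma'\gamma)=\gamma'\phi(\gamma)\text{ for all }\gamma'\in\Gamma',\ \gamma\in\Gamma\}$$
is a product of $m$ copies of $\widetilde M$. The group $\Gamma$ acts on it isometrically by $(\gamma\phi)(\gamma_1)=\phi(\gamma_1\gamma)$. A nontrivial element of $\Gamma'$ acts on each factor as a nontrivial deck transformation, so its displacement is uniformly bounded below.

Embed $\Gamma/\Gamma'$ in $SU(l)$ for some $l\ge2$, and let $\Gamma$ act on $SU(l)$, with a bi-invariant metric, by left translations. Then every nontrivial element of $\Gamma$ moves every point of $X\times SU(l)$ by at least a fixed amount. This product is simply connected, and it has $\Ric>0$ and bounded geometry. Its quotient by $\Gamma$ is the required manifold.
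\end{proof}

\appendix

\section{Two curvature computations}

\begin{proof}[Proof of Proposition \ref{prop_start}]
By Malcev's theorem, $\Gamma$ is a lattice in a simply connected nilpotent Lie group $N$. Choose a basis $X_1,\dots,X_k$ of its Lie algebra such that $[X_i,X_j]$ lies in the span of the $X_l$ with $l>\max(i,j)$. Let $X^1,\dots,X^k$ be the dual left-invariant forms. On $\R^q\times(\Gamma\backslash N)$, with $t$ the radial coordinate of $\R^q$, we put
$$g=dt^2+u^2g_{S^{q-1}}+\sum_{i=1}^kh_i^2(X^i)^2,\qquad r=\sqrt{1+t^2},\quad u=t\,r^{-\eta},\quad h_i=r^{-3^i}.$$
This is a smooth complete metric, and $r$ is comparable to $1+d(p,\cdot)$.

In the orthonormal frame $X_i/h_i$, the structure constants of $N$ are $O(r^{-1})$. Near a point of the universal cover with large $t$, we use the following coordinates: $t$, normal coordinates on the sphere, and exponential coordinates on $N$ with respect to this frame at the given point. They form an embedded chart of radius $c\,r^{1-\eta}$ in which the rescaled metric is uniformly bounded in every $C^k$. Hence the triple is $\eta$-regular. A loop at $x$ of length at most $r(x)$ projects to a loop of length at most $Cr(x)^{1+3^k}$ in $\Gamma\backslash N$ with a fixed metric. So we may take $B_0=1+3^k$.

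In the following estimates, $C$ does not depend on $q$. We have $u'=r^{-\eta}(1-\eta t^2/r^2)$, and therefore
$$-\frac{u''}{u}\ge\frac{\eta(1-\eta)}{r^2},\qquad -\frac{u'h_i'}{uh_i}\ge\frac{1-\eta}{r^2},\qquad \frac{1-(u')^2}{u^2}\ge\frac{r^{2\eta}-1}{t^2}\ge\frac{\eta}{r^2}.$$
Moreover, $|h_i'/h_i|^2+|h_i''/h_i|\le Cr^{-2}$, and the nilmanifolds have $|\Ric|\le Cr^{-2}$.

Let $\mathcal S$ be the shape operator of the level sets of $t$. By the Codazzi equation, $\Ric(\partial_t,X_i)=\pm\mathrm{tr}(\mathcal S\circ\mathrm{ad}_{X_i})$. This vanishes, because $\mathcal S$ is diagonal and $\mathrm{ad}_{X_i}$ is strictly triangular. The mixed terms involving the sphere vanish by symmetry. For unit vectors $Y$ tangent to the sphere and $X$ tangent to the nilmanifold, the usual formulas for a metric $dt^2+g_t$ give
\begin{align*}
r^2\,\Ric(\partial_t,\partial_t)&\ge(q-1)\eta(1-\eta)-C,\\
r^2\,\Ric(Y,Y)&\ge(q-2)\eta,\\
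r^2\,\Ric(X,X)&\ge(q-1)(1-\eta)-C.
\end{align*}
Finally, the eigenvalues of $\Hess r$ are $r''$, $r'u'/u$, and $r'h_i'/h_i$, and all of them are at most $1/r$. So the triple is $A$-positive when $q$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_hopf}]
Fix a point of $S^2$, which we call the pole, and use polar coordinates $(t,\phi)$ around it. In a suitable local trivialization, with $y$ denoting the point of $W$,
$$g'=h^2g_{S^2}+\hat g(dy+\alpha w,dy+\alpha w),\qquad \alpha=\pm\tfrac12(1-\cos t)\,d\phi.$$
Rotations in $\phi$ are isometries, and their fixed set is the fiber over the pole. Hence the fibers are totally geodesic, the mixed terms of both tensors vanish, and their horizontal parts are multiples of $g'$.

Let $\partial_1,\partial_2$ be the normal coordinate fields of $S^2$ at the pole. Along a geodesic in the fiber with unit tangent $Y$, they are orthogonal Jacobi fields of length $h$. The Koszul formula gives
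$$\langle\nabla_Y\partial_1,\partial_2\rangle=\tfrac12\langle w,Y\rangle\,d\alpha(\partial_1,\partial_2)=\pm\tfrac14\langle w,Y\rangle.$$
So $\partial_1$ rotates with angular speed $|\langle w,Y\rangle|/(4h^2)$, and the Jacobi equation yields
$$\sec(Y,\partial_i)=-\frac{\Hess h(Y,Y)}{h}+\frac{\langle w,Y\rangle^2}{16h^4}.$$

The surface $\{y=\mathrm{const}\}$ has the induced metric $h^2g_{S^2}+|w|^2\alpha^2$, whose Gauss curvature at the pole is $h^{-2}-\frac3{16}|w|^2h^{-4}$. At the pole, both $\alpha$ and the symmetric part of $\nabla\alpha$ vanish, so the second fundamental form of the surface is $-g'\otimes\nabla\log h$. This gives the formula for $\Hess_{g'}u$. By the Gauss equation,
$$\sec(\partial_1,\partial_2)=\frac{1-|dh|^2}{h^2}-\frac{3|w|^2}{16h^4}.$$
Summing these sectional curvatures gives the formula for $\Ric_{g'}$.
\end{proof}

\end{document}
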